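\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assum}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\sB}{\mathscr B}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Rea}{\operatorname{Re}}

\title{Scalar equations driven by fractional Brownian motion and jumps:\\ the exact range of strong well-posedness for distributional drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
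\maketitle

\begin{abstract}
We consider scalar stochastic differential equations whose additive noise is the sum of a fractional Brownian motion and an independent jump process. Let $\gamma\in(0,1)$ be the small-scale index of the noise, which equals the Hurst parameter unless the jumps are rougher. For time-dependent drifts in $L^q_t\cB^\alpha_p$, with Besov regularity $\alpha\le0$, we prove strong existence, pathwise uniqueness of locally regular solutions, and stability under smooth approximation, provided that
\[
\alpha>\frac1{p\wedge2}-\frac1{2\gamma},\qquad \frac1q+\gamma\Big(\frac1p-\alpha\Big)\le1-\gamma,
\]
the second inequality being strict when $q=\infty$. Stability fails for all other exponents, including those on the boundary. This extends a theorem of Bai and Ma to the optimal range on this scale, and the distributional drift theorem of Bass and Chen to every Hurst parameter.
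\end{abstract}

\noindent\textit{Keywords:} distributional drift; fractional Brownian motion; Krylov estimates; pathwise uniqueness; Poisson point process; time reversal.

\section{Introduction}

The subject of this paper is the scalar stochastic differential equation (SDE)
\begin{equation}\label{SDE}
X_t=x+\int_0^tb(s,X_s)\dd s+\sigma B^H_t-L_t,\qquad t\in[0,1],
\end{equation}
in which $B^H$ is a fractional Brownian motion (fBM) with Hurst parameter $H\in(0,1)$ and $L$ is an independent process with jumps. Other time horizons reduce to this one by scaling.

Bai and Ma \cite{BaiMa} proposed \eqref{SDE} as a model for the reserve of an insurer, with $L$ the accumulated claims, and asked how little has to be assumed about $b$. Building on Nualart and Ouknine \cite{NO}, they obtained a unique strong solution when $L$ is a Poisson point process. For $H<1/2$ they assume a growth bound on $b$. For $H>1/2$ they assume H\"older continuity, of order greater than $1-1/(2H)$ in space and greater than $H-1/2$ in time.

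We answer their question on the scale $L^q([0,1];\cB^\alpha_p)$, where $\cB^\alpha_p$ is the Besov space $B^\alpha_{p,\infty}$ for $\alpha<0$, and $\cB^0_p=L^p$ for $p>1$. The noise enters through one number $\gamma$. If $\sigma\ne0$, then $\gamma=H$ for the processes $L$ of \cite{BaiMa}, and $\gamma=H\wedge(1/a)$ for an $a$-stable process $L$. The conditions are
\begin{gather}
\alpha>\frac1{p\wedge2}-\frac1{2\gamma},\tag{A}\label{A}\\
\frac1q+\gamma\Big(\frac1p-\alpha\Big)\le1-\gamma,\quad\text{with strict inequality if }q=\infty.\tag{B}\label{B}
\end{gather}
Under \eqref{A} and \eqref{B} there is a unique locally regular solution. It is strong, and it is the limit of the solutions with smoothed drifts. If either condition fails, those solutions need not converge.

We compare this with earlier work, first for $L=0$.
\begin{itemize}
\item In every dimension, Catellier and Gubinelli \cite{CG} proved strong well-posedness for $p=\infty$ and $\alpha>1-1/(2H)$. Galeati and Gerencs\'er \cite{GG} allowed time dependence. They also proved weak existence for $p=\infty$ under \eqref{A} and the strict form of \eqref{B}. Hess-Childs and Rowan \cite{HR} give counterexamples to pathwise uniqueness below $1-1/(2H)$ in higher dimension.
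\item For $p=\infty$ and $H\le1/2$, uniqueness \emph{in law} throughout the weak existence range is due to Butkovsky and Mytnik \cite{BM} for autonomous drifts and to Lagelouze \cite{Lag} in general. On the line, \cite{BM} obtains pathwise uniqueness in part of that range. For Brownian motion and autonomous drifts, the range $\alpha>-1/2$ goes back to Bass and Chen \cite{BC}.
\item For $H>1/2$ and autonomous drifts, weak uniqueness is known when $\alpha>1-3/(4H)$ and $H<3/4$ \cite{Lag}, and when $b$ is bounded and $H<(1+\sqrt5)/4$ \cite{BLL}. S\"onmez and Mishura \cite{SM} proved pathwise uniqueness for the sign drift.
\item For $H<1/2$, Butkovsky, L\^e and Matsuda \cite{BLMa} treat $L^q_tL^p_x$ under the strict form of \eqref{B} and further conditions coming from Girsanov's theorem. Measure-valued drifts are studied in \cite{ART,BLMy}, with strong well-posedness for nonnegative measures when $H<(\sqrt{13}-3)/2$.
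\end{itemize}
For stable noise alone, see Athreya, Butkovsky and Mytnik \cite{ABM}, who treat autonomous drifts on the line with $p=\infty$ under \eqref{A}, and Chaudru de Raynal and Menozzi \cite{CM}.

On the line, our theorem gives pathwise uniqueness for distributional drifts in the whole weak existence range of \cite{GG}, for every $H$. It also covers finite $p$ and the scaling-critical case. Special cases are Borel drifts of linear growth for all $H$, and finite signed measures for all $H<1/2$.

The difficulty is that in this range we have neither a Gronwall argument, nor Girsanov's theorem, nor the Markov property. We use two facts instead. First, by \eqref{A}, two solutions started at the same point are on average at distance $O(h^{1+\kappa})$ after time $h$. Second, on the line, continuity of the flow in the starting point is a non-concentration property of the backward flow, and the reversed noise is as nondeterministic as the noise itself.

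Several ingredients are borrowed. Our dyadic expansion is the one behind L\^e's stochastic sewing lemma \cite{Le}, with the shifted conditioning of \cite{Ger}. A square-root estimate like Lemma \ref{main}(c) is used in \cite{BM}. Local errors are summed along a flow as in Shaposhnikov \cite{Sha}, and the duality between a monotone flow and its inverse is classical. Krylov estimates for perturbations of finite variation appear in \cite{BLMy,BG}.

Section \ref{sec2} describes the function spaces and the noise, and Section \ref{sec3} states the results. Section \ref{sec4} contains the estimates for smooth drifts. Existence and uniqueness are proved in Section \ref{sec5}, function-valued drifts are treated in Section \ref{sec6}, and the counterexamples are built in Section \ref{sec7}.

\section{Preliminaries}\label{sec2}

We write $\|\cdot\|_m$ for the norm of $L^m(\Omega)$ and $|U|_I=\sup_{u,v\in I}|U_u-U_v|$ for the oscillation of a path. For an interval $J$, let $\cD_k(J)$ be its partition into $2^k$ equal intervals. These are the \emph{dyadic subintervals} of $J$. For $\rho>0$ put
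\[
V_\rho(y)=\frac1{\rho+|y|},\qquad \Theta_\rho(y)=\min\{y^2/\rho,|y|\}.
\]
Then $\Theta_\rho(y+z)\le4\Theta_\rho(y)+4\Theta_\rho(z)$, and
\begin{equation}\label{peetre}
V_\rho(y+z)\le V_\rho(y)(1+|z|/\rho).
\end{equation}

\subsection{The drifts}

Throughout, $\alpha\le0$ and $p,q\in[1,\infty]$. Let $P_\delta$ be convolution with the centred Gaussian density of variance $\delta^2$. The space $\cB^\alpha_p$ consists of the tempered distributions with
\[
\|f\|_{\alpha,p}=\sup_{0<\delta\le1}\delta^{-\alpha}\|P_\delta f\|_{L^p}<\infty .
\]
For $\alpha<0$ this is $B^\alpha_{p,\infty}$ with an equivalent norm. For $\alpha=0$ it is $L^p$ if $p>1$, and the space of finite measures if $p=1$. Young's inequality gives
\begin{equation}\label{embed}
\cB^\alpha_p\subset\cB_2^{\alpha-1/p+1/2},\qquad p<2.
\end{equation}
For an integer $\nu\ge|\alpha|$, the bound $\|P_\delta F^{(\nu)}\|_{L^p}\le C\min\{\|F^{(\nu)}\|_{L^p},\delta^{-\nu}\|F\|_{L^p}\}$ gives
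\begin{equation}\label{bump}
\|F^{(\nu)}\|_{\alpha,p}\le C\rho^{-\alpha}\big(\|F^{(\nu)}\|_{L^p}+\rho^{-\nu}\|F\|_{L^p}\big),\qquad\rho>0.
\end{equation}

Let $\sB=L^q([0,1];\cB^\alpha_p)$, where measurability means that $P_\delta b$ is Borel in $(t,y)$. A drift is \emph{smooth} if it belongs to $L^q([0,1];C^1_b)$. It is \emph{dominated} by $g$ if $\|b(t,\cdot)\|_{\alpha,p}\le g(t)$ for a.e.\ $t$. A sequence of smooth drifts $b_n$ \emph{approximates} $b\in\sB$ if all $b_n$ are dominated by one $g\in L^q$ and
\[
\int_0^1\|P_\delta(b_n-b)(t,\cdot)\|_{L^\infty}\dd t\to0\qquad\text{for every }\delta>0.
\]
For example, $P_{1/n}b$ approximates $b$. With a smooth drift, \eqref{SDE} is solved path by path and generates a flow of increasing homeomorphisms $\Phi_{s,t}$.

\subsection{The noise}

Put $Z=\sigma B^H-L$. The following assumption is in force throughout.

\begin{assum}\label{noise}
We have $L=L'+L''$, where $B^H$, $L'$, $L''$ are independent. Here $L''$ is any c\`adl\`ag process with $L''_0=0$, and $L'$ is a L\'evy process with bounded jumps, $\E e^{i\xi L'_t}=e^{-t\psi(\xi)}$. For some $\gamma\in(0,1)$,
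\[
|\sigma\xi|^{1/H}+\Rea\psi(\xi)\asymp|\xi|^{1/\gamma}\qquad\text{as }|\xi|\to\infty.
\]
\end{assum}

If $\sigma\neq0$, one may always take $L'=0$ and $\gamma=H$, so that nothing is required of $L$ except independence. The large jumps of a L\'evy process can be placed in $L''$.

The \emph{leading part} of the noise is $Z^*=\sigma B^H$ if $\sigma\ne0$ and $\gamma=H$. Otherwise $\Rea\psi(\xi)\asymp|\xi|^{1/\gamma}$, and we put $Z^*=-L'$. A filtration $\mathbb F$ satisfying the usual hypotheses is \emph{admissible} if
\begin{itemize}
\item $Z^*$ is adapted and the path $Z-Z^*$ is $\cF_0$-measurable;
\item for every $s$, the path $Z^*$ is conditionally independent of $\cF_s$ given $Z^*|_{[0,s]}$.
\end{itemize}
This covers the usual setting of weak solutions, used in \cite{BaiMa}. There $B^H$ is the Volterra transform of an $\mathbb F$-Brownian motion and $L$ comes from an $\mathbb F$-Poisson point process. The increments after $s$ of these two drivers are independent of each other and jointly independent of $\cF_s$ \cite[Theorem II-6.3]{IW}. Hence adding $Z-Z^*$ to $\cF_0$ produces an admissible filtration.

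Sections \ref{sec4}--\ref{sec6} rest on the following property of a measurable process $Z$ adapted to a filtration $(\cG_u)$.
\begin{itemize}
\item[(N)] For $u<r$ we have $Z_r=m_{u,r}+N_{u,r}$, where $m_{u,r}$ is $\cG_u$-measurable and $N_{u,r}$ is centred, infinitely divisible and independent of $\cG_u$. For fixed $C,\delta_0>0$, the variable $N=N_{u,r}/(r-u)^\gamma$ satisfies
\[
\|N\|_{1+\delta_0}\le C,\qquad|\E e^{i\xi N}|\le Ce^{-|\xi|/C}.
\]
\end{itemize}
We take $m_{u,r}$ measurable in $r$, and put $m_{r,r}=Z_r$, $N_{r,r}=0$.

\begin{lem}\label{LND}
\textup{(a)} For some $\delta_0>0$, $\|\,|\sigma B^H-L'|_I\|_{1+\delta_0}\le C|I|^\gamma$ for all intervals $I\subset[0,1]$.

\textup{(b)} The process $Z$ has property \textup{(N)} for every admissible $\mathbb F$. For $s<t$, so does $\hat Z_v=Z_{t-v}-Z_t$, $v\in[0,t-s]$, for the filtration $\hat\cF_v=\cF_s\vee\sigma(\hat Z_u:u\le v)$. The constants do not depend on $s,t$.
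\end{lem}

\begin{proof}
(a) Put $a=2\wedge(1/\gamma)$ and fix $m=1+\delta_0\in(1,a)$. As the jumps are bounded, $\Rea\psi(\xi)\le C|\xi|^a$ for all $\xi$. The $m$th absolute moment of the symmetrization of $L'_h$ is therefore
\[
c_m\int(1-e^{-2h\Rea\psi(\xi)})|\xi|^{-1-m}\dd\xi\le Ch^{m/a}\le Ch^{m\gamma}.
\]
The inequalities of Jensen and Doob, with $|\E L'_h|\le Ch$, give the bound for $L'$. For $\sigma B^H$ it follows by scaling, since $\gamma\le H$ when $\sigma\ne0$.

(b) If $Z^*=-L'$, use independence of increments, part (a), and $\Rea\psi(\xi)\ge c|\xi|^{1/\gamma}-C$.

If $Z^*=\sigma B^H$, then in both directions of time $N_{u,r}$ is the residual in a Gaussian regression. One regresses the increment over an interval $I$ of length $r-u$ on certain increments outside $I$. By admissibility the residual is independent of the whole conditioning $\sigma$-field. It remains to bound its variance below by $c|I|^{2H}$. For step functions $f$,
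\begin{equation}\label{spec}
\Big\|\int f\dd B^H\Big\|_2^2=c_H\int|\hat f(\xi)|^2|\xi|^{1-2H}\dd\xi.
\end{equation}
Suppose $f=1$ on $I$, and let $\chi$ be a fixed smooth probability density rescaled to have support in $I$. Plancherel's identity and the Cauchy--Schwarz inequality give $1=\int f\chi\le C|I|^{-H}\|\int f\dd B^H\|_2$, as required.
\end{proof}

\begin{lem}\label{smooth}
Assume \textup{(N)} and let $\rho=(r-u)^\gamma\le1$. The density of $-N_{u,r}$ is $\phi*\phi$ for a probability density $\phi$. Both $\phi$ and $\phi*\phi$ are at most $CV_\rho$, and for $j=0,1$,
\[
\|\partial^j\phi*f\|_{L^p}\le C\rho^{\alpha-j}\|f\|_{\alpha,p},\qquad
\|\partial^j\phi*\phi*f\|_{L^\infty}\le C\rho^{\alpha-j-1/p}\|f\|_{\alpha,p}.
\]
\end{lem}

\begin{proof}
First rescale to $\rho=1$. Let $\phi_1$ be the fourth convolution root of the law, and put $\phi=\phi_1*\phi_1$. Both have exponentially decaying Fourier transforms, hence bounded densities. Both have bounded first absolute moments, by Jensen's inequality. Thus
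\[
\phi(y)\le2\|\phi_1\|_{L^\infty}\int_{|z|\ge|y|/2}\phi_1(z)\dd z\le CV_1(y),
\]
and the same argument applies to $\phi*\phi$. Since $\hat\phi=\hat\phi_1^2$ and its derivative decay exponentially, $(1+|y|)\partial^n\phi$ is bounded in $L^2$ for each $n$.

Undoing the scaling, we get $\|\partial^n\phi\|_{L^1}\le C_n\rho^{-n}$. This gives the first estimate for $\alpha=0$. For $\alpha<0$, Bernstein's inequality bounds the contribution of the $i$th Littlewood--Paley block of $f$ by $C\rho^{-j}\min\{1,(2^i\rho)^{-n}\}2^{-i\alpha}\|f\|_{\alpha,p}$. Take $n>|\alpha|$ and sum over $i$. The second estimate follows from the first, H\"older's inequality and $\phi\le C/\rho$.
\end{proof}

\section{The problem}\label{sec3}

As usual for distributional drifts, we ask for some regularity of the drift part $X-Z$. A continuous adapted process $U$ is \emph{$\e$-tame} on an interval if, for all $u<v$ in it,
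\[
\E\big[\,|U|_{[u,v]}\,\big|\,\cF_u\big]\le\e(v-u)^\gamma .
\]
This property is preserved by convex combinations and by stopping. Put
\[
Q(U;J)=\sup\sum_I\E\,\Theta_{|I|^\gamma}(|U|_I),
\]
the supremum being over finite families of non-overlapping dyadic subintervals $I$ of $J$. This quantity is superadditive over dyadic subintervals, does not increase under stopping, and is at most the expected total variation of $U$.

We call $U$ \emph{regular} if $Q(U;[0,1])<\infty$ and, for every $\e>0$, it is $\e$-tame on all sufficiently short intervals. It is \emph{locally regular} if $U_{\cdot\wedge\tau_n}$ is regular for some stopping times $\tau_n\le1$ with $\PP(\tau_n=1)\to1$.

\begin{defn}
Let $X$ be adapted to an admissible filtration.
\begin{itemize}
\item[(i)] For $b\in\sB$, $X$ is a \emph{locally regular solution} if $X-Z$ is locally regular and $x+\int_0^\cdot b_n(r,X_r)\dd r\to X-Z$ uniformly in probability for some sequence $b_n$ approximating $b$.
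\item[(ii)] For a Borel function $b$, $X$ is a \emph{classical solution} if $\int_0^1|b(r,X_r)|\dd r<\infty$ and \eqref{SDE} holds, almost surely.
\end{itemize}
A solution is \emph{strong} if it is adapted to the completed filtration of $Z$.
\end{defn}

\begin{defn}
Equation \eqref{SDE} is \emph{stable in $\sB$} if, for all $x$, all $b\in\sB$ and all sequences $b_n$ approximating $b$, the solutions $X^n$ with drifts $b_n$ converge uniformly in probability.
\end{defn}

Interlacing two sequences shows that the limit then depends only on $x$ and $b$. Our main result is the following.

\begin{theorem}\label{T1}
Let $\alpha\le0$ and $p,q\in[1,\infty]$.
\begin{itemize}
\item[\textup{(i)}] If \eqref{A} and \eqref{B} hold, then \eqref{SDE} is stable in $\sB$. For every $x$ and $b\in\sB$, the limit is a strong locally regular solution, and every locally regular solution is indistinguishable from it. In particular, pathwise uniqueness and uniqueness in law hold.
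\item[\textup{(ii)}] Suppose $\PP(L''\equiv0)>0$. If \eqref{A} or \eqref{B} fails, then \eqref{SDE} is not stable in $\sB$.
\end{itemize}
\end{theorem}

For function-valued drifts no restriction on the solution is needed.

\begin{theorem}\label{T2}
Suppose \eqref{B} holds with $\alpha=0$. Let $b$ be Borel, with $|b(t,y)|\le b_0(t,y)+K(1+|y|)$ for some $b_0\in L^q([0,1];L^p)$. Then \eqref{SDE} has exactly one classical solution, and it is strong.

If \eqref{B} fails with $\alpha=0$ and $\PP(L''\equiv0)>0$, then for some $b\in L^q([0,1];L^p)$ there are two strong classical solutions from $x=0$ with different laws.
\end{theorem}

\begin{rem}
(1) The drifts in \cite[Theorem 7.1]{BaiMa} have at most linear growth, so that theorem is contained in Theorem \ref{T2} with $b_0=0$ and $L'=0$. The moment condition in \cite{BaiMa} forces $L$ to have finitely many jumps. Hence $\PP(L\equiv0)>0$, and our negative results apply to their noise as well. Some condition on $L''$ is needed for these, since $L''$ could otherwise be a rougher noise.

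(2) The class used in \cite{BM} requires $\|Y_t-Y_s\|_m\le C_m|t-s|^{(1+\gamma)/2}$ for $Y=X-Z$ and all $m$. Such a $Y$ is locally regular. Indeed, Kolmogorov's criterion gives $\E|Y|_I^2\le C|I|^{1+\gamma}$, so $Q(Y;[0,1])<\infty$. It also gives a finite H\"older seminorm of some order greater than $\gamma$, and one stops when this seminorm reaches $n$.

(3) For distributional drifts we make no claim about solutions that are not locally regular. When only \eqref{A} fails, what we disprove is stability. We do not study renormalized equations in that range.
\end{rem}

\section{Estimates for smooth drifts}\label{sec4}

In this section and the next we assume \eqref{A} and \eqref{B}. By \eqref{embed}, which preserves both conditions, we may take $p\ge2$. Fix a dominating function $g\in L^q$ and put
\[
\theta=\gamma\Big(\frac1p-\alpha\Big),\qquad \omega(\ell)=\ell^{1-\gamma-\theta-1/q}\sup_{|I|=\ell}\|g\|_{L^q(I)}.
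\]
By \eqref{B}, $\omega(\ell)\downarrow0$ as $\ell\downarrow0$. By \eqref{A} and \eqref{B}, we can choose $\mu\in(1,2)$ and $\kappa\in(0,1/4)$ with
\[
\frac1\mu>\frac1q+\frac\gamma p,\qquad 2\kappa=1+\Big(\alpha-\frac12\Big)\gamma-\frac1\mu .
\]
Up to and including Proposition \ref{apriori}, $Z$ is any process with property (N) for a filtration $(\cG_u)$ on an interval $[s,t]$ of length $\ell\le1$. Tameness refers to this filtration. Constants depend only on the exponents and the constants in (N).

We begin by showing that a tame perturbation can hardly concentrate the law of the noise.

\begin{lem}\label{dens}
There is $\e_0\in(0,1)$ with the following property. Let $U$ be $\e_0$-tame on $[s,t]$, let $s\le v\le r\le t$, and let $\rho>0$ satisfy $(r-v)^\gamma\le\rho\le\rho_0:=(r-s)^\gamma$. Then for all $z$,
\[
\E[V_\rho(U_v+m_{v,r}-z)\mid\cG_s]\le C(\rho_0/\rho)^{\kappa/2}\,V_{\rho_0}(U_s+m_{s,r}-z).
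\]
\end{lem}

\begin{proof}
Let $N$ be as in (N) and $\lambda\in(0,1/2)$. We claim that there is $\e(\lambda)>0$ such that every random variable $\Delta$ with $\E|\Delta|\le\e(\lambda)$ satisfies
\begin{equation}\label{onestep}
\E V_\lambda(y+N+\Delta)\le C\log(1/\lambda)V_1(y),\qquad y\in\mathbb R,
\end{equation}
with $C$ independent of $\lambda$. No independence between $N$ and $\Delta$ is assumed.

First let $\Delta=0$. On $\{|y+N|\le1\}$ the density of $N$ is at most $CV_1(y)$, by Lemma \ref{smooth}. On the complement use $V_\lambda\le2V_1$ and \eqref{peetre}. This proves \eqref{onestep} for $\Delta=0$.

Next, for $\delta\le1/2$, the event $\{|y+N|\le\delta(1+|y|)\}$ forces $1+|N|\ge(1+|y|)/2$. By the density and moment bounds, its probability is at most $C\min\{\delta,V_1(y)^{1+\delta_0}\}$. This is at most $\lambda V_1(y)$ for all $y$ if $\delta=\delta(\lambda)$ is small. With $\e(\lambda)=\lambda\delta/2$, the event $\{2|\Delta|>\delta(1+|y|)\}$ also has probability at most $\lambda V_1(y)$. On these two events use $V_\lambda\le1/\lambda$. Outside them, $V_\lambda(y+N+\Delta)\le2V_\lambda(y+N)$. This proves \eqref{onestep}.

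Now put $\rho_k=\lambda^k\rho_0$, $u_k=r-\rho_k^{1/\gamma}$ and $\xi_k=U_{u_k}+m_{u_k,r}-z$. By Jensen's inequality,
\[
V_{\rho_{k+1}}(\xi_{k+1})\le C\,\E[V_{\rho_{k+1}}(\xi_{k+1}+N_{u_{k+1},r})\mid\cG_{u_{k+1}}].
\]
Also $\xi_{k+1}+N_{u_{k+1},r}=\xi_k+N_{u_k,r}+U_{u_{k+1}}-U_{u_k}$. If $\e_0=\e(\lambda)$, then \eqref{onestep}, rescaled and applied conditionally, gives
\[
\E[V_{\rho_{k+1}}(\xi_{k+1})\mid\cG_{u_k}]\le C_1\log(1/\lambda)V_{\rho_k}(\xi_k).
\]
Fix $\lambda$ with $C_1\log(1/\lambda)\le\lambda^{-\kappa/2}$, and iterate up to the index $n$ with $\rho_{n+1}<\rho\le\rho_n$. Then $u_n\le v$ and $V_\rho\le\lambda^{-1}V_{\rho_n}$. The remaining increment is $U_v-U_{u_n}+N_{u_n,r}-N_{v,r}$, whose absolute value has conditional mean at most $C\rho_n$ given $\cG_{u_n}$. An application of \eqref{peetre} finishes the proof.
\end{proof}

For dyadic subintervals $I,J$ of $[s,t]$, define the deterministic weights
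\begin{gather*}
c_I=\Big(\frac\ell{|I|}\Big)^\kappa|I|^{(\alpha-1/2)\gamma}\int_Ig(r)(r-s)^{-\gamma/p}\dd r,\\
w_k(J)=\Big(\sum_{I\in\cD_k(J)}c_I^2\Big)^{1/2},\qquad W(J)=\Big(\sum_{k\ge0}w_k(J)\Big)^2.
\end{gather*}
The function $G(r)=g(r)(r-s)^{-\gamma/p}$ satisfies $\|G\|_{L^\mu([s,t])}\le C\ell^{1/\mu-1/q-\gamma/p}\|g\|_{L^q([s,t])}$. Since $\int_IG\le|I|^{1-1/\mu}\|G\|_{L^\mu(I)}$ and $\mu\le2$, we obtain
\begin{equation}\label{wk}
w_k([s,t])\le C\omega(\ell)\ell^{\gamma/2}2^{-\kappa k}.
\end{equation}
Group the intervals $I$ by length and apply Minkowski's inequality. This shows that $W$ is superadditive over dyadic subintervals, and that
\begin{equation}\label{Wsum}
\sum_{J\in\cD_j([s,t])}W(J)\le\Big(\sum_{k\ge j}w_k([s,t])\Big)^2\le C\omega(\ell)^2\ell^\gamma2^{-2\kappa j}.
\end{equation}

\begin{lem}\label{main}
Let $f$ be smooth and dominated by $g$, and let $U,U'$ be $\e_0$-tame on $[s,t]$. Put $A^U_u=\int_s^uf(r,U_r+Z_r)\dd r$. For every dyadic subinterval $J$ of $[s,t]$:
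\begin{itemize}
\item[\textup{(a)}] $|A^U|_J\le M+M'$ for nonnegative variables with $\E M^2\le C|J|^\gamma W(J)$ and $\E M'\le C\sqrt{W(J)Q(U;J)}$;
\item[\textup{(b)}] $Q(A^U;J)\le CW(J)+C\sqrt{W(J)Q(U;J)}$;
\item[\textup{(c)}] $\E|A^U-A^{U'}|_J\le C\sqrt{W(J)}\,\big(\E\sup_J|U-U'|+Q(U;J)+Q(U';J)\big)^{1/2}$.
\end{itemize}
Moreover:
\begin{itemize}
\item[\textup{(d)}] if $f_n$ approximates $0$ and is dominated by $g$, and the $U^n$ are $\e_0$-tame with $\sup_nQ(U^n;[s,t])<\infty$, then $\E\sup_{u\le t}|\int_s^uf_n(r,U^n_r+Z_r)\dd r|\to0$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: a bound at one time.} For $v<r$, let $\rho=(r-v)^\gamma$ and
\[
F_{v,r}(y)=\E[f(r,y+Z_r)\mid\cG_v]=(\phi*\phi*f(r,\cdot))(y+m_{v,r}).
\]
For $j=0,1$ and $p<\infty$, Jensen's inequality and Lemmas \ref{smooth} and \ref{dens} give
\begin{align*}
\E|\partial^jF_{v,r}(U_v)|^p&\le C\int|\partial^j\phi*f(r,\cdot)|^p(z)\,\E V_\rho(U_v+m_{v,r}-z)\dd z\\
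&\le C\big(g(r)\rho^{\alpha-j}\big)^p\Big(\frac\ell{r-v}\Big)^\kappa(r-s)^{-\gamma}.
\end{align*}
For $p=\infty$ we use Lemma \ref{smooth} alone. Given any two $\e_0$-tame processes $U^1,U^2$, put
\[
\Lambda_{v,r}=|F_{v,r}(U^1_v)|+|F_{v,r}(U^2_v)|+\rho\int_0^1|\partial F_{v,r}(\lambda U^1_v+(1-\lambda)U^2_v)|\dd\lambda.
\]
Then
\begin{equation}\label{point}
|F_{v,r}(U^1_v)|\le\Lambda_{v,r},\qquad|F_{v,r}(U^1_v)-F_{v,r}(U^2_v)|\le\Lambda_{v,r}\min\{1,|U^1_v-U^2_v|/\rho\}.
\end{equation}
Convex combinations are tame and $p\ge2$. Hence, if $I$ is dyadic and $r-v\ge|I|$ for all $r\in I$,
\begin{equation}\label{Lam}
\Big\|\int_I\Lambda_{v,r}\dd r\Big\|_2\le C|I|^{\gamma/2}c_I.
\end{equation}
Below, $U^1$ and $U^2$ are always $U$ or $U'$, possibly stopped at deterministic times.

\emph{Step 2: the expansion.} Let $J=[s',t']$ and $h_k=2^{-k}|J|$. For $r$ in the $i$th interval of $\cD_k(J)$, put
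\[
r_k=s'+(i-2)^+h_k,\qquad a_k(r)=F_{r_k,r}(U_{r_k}).
\]
Since $f$ is smooth, $a_k(r)\to f(r,U_r+Z_r)$ in $L^1(J\times\Omega)$. For $k\ge1$ define
\begin{align*}
d_k(r)&=F_{r_k,r}(U_{r_k})-F_{r_k,r}(U_{r_{k-1}}),\\
e_k(r)&=F_{r_k,r}(U_{r_{k-1}})-F_{r_{k-1},r}(U_{r_{k-1}}).
\end{align*}
Let $e'_k$ be $a_0$ times the indicator of the second interval of $\cD_k(J)$. These intervals, for $k\ge1$, partition $J$ up to endpoints. Therefore
\begin{equation}\label{exp}
f(r,U_r+Z_r)=a_0+\sum_{k\ge1}(d_k+e_k)=\sum_{k\ge1}(d_k+e_k+e_k').
\end{equation}
The $k$th terms vanish on the first interval of $\cD_k(J)$. On the other intervals they involve only functions $F_{v,r}$ with $r-v\ge h_k$, so \eqref{Lam} applies.

\emph{Step 3: the terms $d_k$.} On each $I\in\cD_k(J)$, the points $r_{k-1}\le r_k$ are constant. The interval $[r_{k-1},r_k]$ is a union of at most two members of $\cD_k(J)$, and each member is used at most twice. Since $\min\{1,|y|/\rho\}^2\le\Theta_\rho(y)/\rho$, the Cauchy--Schwarz inequality gives
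\begin{equation}\label{dk}
\E\int_J|d_k|\le C\sum_{I\in\cD_k(J)}c_I\big(\E\,\Theta_{h_k^\gamma}(U_{r_k}-U_{r_{k-1}})\big)^{1/2}\le Cw_k(J)\sqrt{Q(U;J)}.
\end{equation}

\emph{Step 4: the terms $e_k$ and $e_k'$.} The integral of $e_k$ over the $i$th interval is measurable at time $s'+(i-2)^+h_k$. It is centred given the $\sigma$-field at time $s'+(i-4)^+h_k$. So the even and the odd indices $i$ give two martingale difference sequences. Put $S_k=\sup_{u\in J}|\int_{s'}^u(e_k+e'_k)|$. By the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{BDG}
\|S_k\|_m\le C\Big\|\Big(\sum_{I\in\cD_k(J)}\Big(\int_I(|e_k|+|e_k'|)\Big)^2\Big)^{1/2}\Big\|_m,\qquad m=1,2.
\end{equation}
Here an incomplete last interval, and the single interval carrying $e_k'$, are bounded directly by the square function. With $m=2$, \eqref{Lam} gives $\|S_k\|_2\le Ch_k^{\gamma/2}w_k(J)$. Summing this and \eqref{dk} over $k$ proves (a).

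By (a), $\E\,\Theta_{|J|^\gamma}(|A^U|_J)\le CW(J)+C\sqrt{W(J)Q(U;J)}$. Apply this to each member of a non-overlapping dyadic family, and use the Cauchy--Schwarz inequality and superadditivity. This proves (b).

For (c), subtract the expansions for $U$ and $U'$, and bound both series of $d_k$ by \eqref{dk}. Let $D=\sup_J|U-U'|$. By \eqref{point}, the differences of the remaining $k$th terms are bounded by sums of at most three terms $\Lambda_{v,r}(D/h_k^\gamma)^{1/2}$. Inequality \eqref{BDG} holds for these differences too. With $m=1$, the Cauchy--Schwarz inequality and \eqref{Lam} bound its right side by $C(\E D)^{1/2}w_k(J)$. Summing over $k$ proves (c).

\emph{Step 5: proof of} (d). Take $J=[s,t]$. By Steps 3 and 4 and \eqref{wk}, replacing the integrand by $a_k$ costs $O(2^{-\kappa k})$, uniformly in $n$. Fix $k$ and put $l(r)=(r-s)\wedge h_k$, so that $l(r)\le r-r_k$. Lemma \ref{smooth} gives, for every $\delta>0$,
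\[
|a_k(r)|\le Cg(r)l(r)^{-\theta},\qquad|a_k(r)|\le\|P_\delta f_n(r,\cdot)\|_{L^\infty}+C\delta g(r)l(r)^{-\theta-\gamma}.
\]
The first bound is integrable because $\theta+1/q<1$. Use it near $s$ and use the second elsewhere. Letting $n\to\infty$ and then $\delta\to0$ shows that $\E\int_J|a_k|\to0$.
\end{proof}

Suppose that $U$ is $\e_0$-tame on $[s,t]$ and solves $\dot U_r=f(r,U_r+Z_r)$ on $J$. Then $Q(U;J)=Q(A^U;J)$, and this is finite because $f$ is smooth. So (b) gives
\begin{equation}\label{QW}
Q(U;J)\le CW(J).
\end{equation}

\begin{prop}\label{apriori}
There is $\ell_0>0$, depending on $g$ only through an upper bound for $\omega$, with the following property. Let $t-s\le\ell_0$, let $f$ be smooth and dominated by $g$, and let $U$ be an adapted solution of $\dot U_r=f(r,U_r+Z_r)$ on $[s,t]$. Then for $s\le u<v\le t$,
\[
\E\big[\,|U|_{[u,v]}\mid\cG_u\big]\le C_0\,\omega(v-u)(v-u)^\gamma\le\tfrac12\e_0(v-u)^\gamma .
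\]
\end{prop}

\begin{proof}
Suppose that $U$ is $\e_0$-tame on $[u,v]$ and $\omega(v-u)\le1$. Conditioning on an event of positive probability in $\cG_u$ preserves (N) and tameness on $[u,v]$. Apply Lemma \ref{main}(a), \eqref{QW} and \eqref{Wsum} under the conditioned measure, with $[u,v]$ as the base interval. This gives the first inequality. The second holds if $\omega(\ell_0)\le1\wedge\e_0/(2C_0)$.

It remains to check tameness. By \eqref{B} and H\"older's inequality, $\int_I\|f(r,\cdot)\|_{L^\infty}\dd r=o(|I|^\gamma)$ uniformly as $|I|\to0$. So $U$ is $\e_0$-tame on all intervals of some small length. By the first paragraph it is $\e_0/2$-tame on them. The triangle inequality then makes it $\e_0$-tame on intervals up to twice as long. Finitely many doublings reach $[s,t]$.
\end{proof}

We return to the noise of Assumption \ref{noise} and an admissible filtration. The next step uses the order of the real line. Let $\chi_R(y)=(y\wedge R)\vee(-R)$.

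\begin{prop}\label{holder}
Let $\Phi$ be the flow of a smooth drift $f$ dominated by $g$, and let $0\le t-s\le\ell_0$. For $\cF_s$-measurable $y,y'$,
\[
\E\big[\,|\chi_R(\Phi_{s,t}(y))-\chi_R(\Phi_{s,t}(y'))|\,\big|\,\cF_s\big]\le C_R|y-y'|^{1-\kappa/2}.
\]
\end{prop}

\begin{proof}
By discrete approximation and continuity of the flow, we may take $y<y'$ deterministic. Put $\delta=y'-y$ and $\rho_0=(t-s)^\gamma$. If $\delta>\rho_0$, Proposition \ref{apriori} bounds the left side by $\min\{2\delta,2R\}$, which suffices.

Let $\delta\le\rho_0$. For fixed $z$, the process $\hat U_v=\Phi_{t-v,t}^{-1}(z)-\hat Z_v$ solves
\[
\hat U_v=z-\int_0^vf(t-r,\hat U_r+\hat Z_r)\dd r.
\]
By Lemma \ref{LND}(b) and Proposition \ref{apriori}, it is $\e_0$-tame for $(\hat\cF_v)$. Lemma \ref{dens}, with $v=r$ the final time, gives
\[
\PP\big(y\le\Phi_{s,t}^{-1}(z)\le y'\mid\cF_s\big)\le2\delta\,\E[V_\delta(\Phi^{-1}_{s,t}(z)-y)\mid\cF_s]\le C\delta(\rho_0/\delta)^{\kappa/2}V_{\rho_0}(z+\hat m-y),
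\]
where $\hat m$ is $\cF_s$-measurable and does not depend on $z$. As $\Phi_{s,t}$ is increasing, the quantity to be estimated is the integral of this probability over $z\in[-R,R]$. It is thus at most $C\delta^{1-\kappa/2}\rho_0^{\kappa/2}\log(1+R/\rho_0)\le C_R\delta^{1-\kappa/2}$.
\end{proof}

\section{Pathwise uniqueness and existence of strong solutions}\label{sec5}

Let $b_n$ approximate $b$ and be dominated by $g$, and let $X^n=Y^n+Z$ be the corresponding solutions. From now on constants may depend on the fixed data, but not on $n$ or $j$. Existence and uniqueness both follow from one comparison.

\begin{prop}\label{compare}
Let $\ell\le\ell_0$ be a negative power of $2$, and let $\tau\le1$ be a stopping time. Let $U^n$ start at $x$ and be $\e_0/2$-tame on all intervals of length $\ell$, with $\sup_nQ(U^n;[0,1])<\infty$. Suppose that
\[
\eta_n:=\E\sup_{u\le\tau}\Big|U^n_u-x-\int_0^ub_n(r,U^n_r+Z_r)\dd r\Big|\to0.
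\]
Then $(U^n_t-Y^n_t)\mathbf 1_{\{t\le\tau\}}\to0$ in probability for every dyadic rational $t$.
\end{prop}

\begin{proof}
Fix a dyadic interval $S=[s,s+\ell]$, and define the weights $W$ relative to $S$. Write $U=U^n$, and let $\Phi$ be the flow of $b_n$.

\emph{Step 1: local errors.} For $J=[s',t']\in\cD_j(S)$, let $U^J$ equal $U$ up to time $s'$ and solve $\dot U^J_r=b_n(r,U^J_r+Z_r)$ afterwards. By Proposition \ref{apriori}, it is $\e_0$-tame on $S$. By \eqref{QW}, $Q(U^J;J)\le CW(J)$.

Put $D_J=\sup_{u\in J}|U_{u\wedge\tau}-U^J_{u\wedge\tau}|$, which is integrable by tameness. Lemma \ref{main}(c), applied to the two stopped processes, gives
\[
\E D_J\le2\eta_n+C\sqrt{W(J)}\,\big(\E D_J+Q(U;J)+W(J)\big)^{1/2}.
\]
Hence $\E D_J\le4\eta_n+CW(J)+C\sqrt{W(J)Q(U;J)}$. By \eqref{Wsum} and the superadditivity of $Q$,
\begin{equation}\label{local}
\sum_{J\in\cD_j(S)}\E D_J\le C(2^j\eta_n+2^{-\kappa j}).
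\end{equation}

\emph{Step 2: summation along the flow.} Let $t\in S$ be a dyadic rational, take $j$ so large that $t$ is a grid point, and put $\xi=U+Z$. Since $\Phi_{s',t'}(\xi_{s'})=U^J_{t'}+Z_{t'}$, we have
\[
\chi_R(\xi_t)-\chi_R(\Phi_{s,t}(\xi_s))=\sum_{J\in\cD_j(S),\,J\subset[s,t]}\big[\chi_R(\Phi_{t',t}(\xi_{t'}))-\chi_R(\Phi_{t',t}(U^J_{t'}+Z_{t'}))\big].
\]
In each term bound $\mathbf 1_{\{t\le\tau\}}$ by $\mathbf 1_{\{t'\le\tau\}}$, and condition on $\cF_{t'}$. Proposition \ref{holder}, Jensen's inequality and \eqref{local} give
\[
\E\big[|\chi_R(\xi_t)-\chi_R(\Phi_{s,t}(\xi_s))|;\,t\le\tau\big]\le C_R\sum_J(\E D_J)^{1-\kappa/2}\le C_R2^{j\kappa/2}(2^j\eta_n+2^{-\kappa j})^{1-\kappa/2}.
\]
Let $n\to\infty$ and then $j\to\infty$. The right side vanishes, because $\kappa/2<\kappa(1-\kappa/2)$.

If the conclusion holds at time $s$, Proposition \ref{holder} allows us to replace $\Phi_{s,t}(\xi_s)$ by $\Phi_{s,t}(X^n_s)=X^n_t$. Tameness bounds $U^n_t$ and $Y^n_t$ in $L^1$, so the truncation can be removed. Thus the conclusion holds at $t$. Induction over the intervals $S$ completes the proof.
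\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\textup{(i)}]
\emph{Stability.} By Proposition \ref{apriori} and \eqref{QW}, the $Y^n$ satisfy the tameness and $Q$ conditions of Proposition \ref{compare}. For any indices $m_n\ge n$, apply Lemma \ref{main}(d) to $(b_{m_n}-b_n)/2$ on each interval $S$. This gives
\begin{equation}\label{defect}
\E\sup_{u\le1}\Big|Y^{m_n}_u-x-\int_0^ub_n(r,X^{m_n}_r)\dd r\Big|\to0.
\end{equation}
Proposition \ref{compare}, with $\tau=1$, shows that $Y^n_t$ is Cauchy in probability for dyadic $t$. Moreover, by \eqref{QW} and \eqref{Wsum},
\[
\E\,\Theta_1\Big(\max_{J\in\cD_j(S)}|Y^n|_J\Big)\le\sum_{J\in\cD_j(S)}Q(Y^n;J)\le C2^{-2\kappa j}.
\]
Hence $Y^n$ converges uniformly in probability to a process $Y$.

\emph{Existence.} Each $Y^n$ is adapted to the completed filtration of $Z$, and so is $Y$. By Fatou's lemma, the bounds of Proposition \ref{apriori} and the bound on $Q$ pass to $Y$, which is therefore regular. Since $m_n$ was arbitrary, \eqref{defect} holds uniformly over indices $m\ge n$. Letting $m\to\infty$ and then $n\to\infty$ shows that $X=Y+Z$ is a solution.

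\emph{Uniqueness.} Let $X'$ be a locally regular solution, with approximating sequence $b_n$. Let $U=(X'-Z)_{\cdot\wedge\tau}$ be regular, and choose $\ell$ so small that $U$ is $\e_0/2$-tame on intervals of length $\ell$. By Lemma \ref{main}(d), the integrals $\int_0^\cdot b_n(r,U_r+Z_r)\dd r$ form a Cauchy sequence in $L^1(\Omega;C[0,1])$. On $[0,\tau]$ their limit is $U-x$. So Proposition \ref{compare} applies with $U^n=U$, and by continuity $X'=X$ on $[0,\tau]$. Since $\PP(\tau=1)$ can be made arbitrarily close to one, $X'=X$.
\end{proof}

\section{Function-valued drifts}\label{sec6}

Here $\alpha=0$, $p\in[1,\infty]$, and \eqref{B} holds. If $q=\infty$ the inequality is strict, so we may lower $q$ and assume $q<\infty$. Adding $\gamma/p<1-\gamma$ and $\gamma/p\le\gamma$ gives $p>2\gamma$. Hence \eqref{A} holds too. We need the following Krylov estimate.

\begin{lem}\label{krylov}
Assume \textup{(N)} on an interval $I$ of length $\ell\le1$. Let $U$ be continuous and adapted, with expected total variation $v<\infty$ on $I$. For Borel $f\ge0$,
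\[
\E\int_If(r,U_r+Z_r)\dd r\le C\|f\|_{L^q(I;L^p)}\big(\ell^\gamma+\ell^{\gamma/q}v^{1-1/q}\big).
\]
\end{lem}

\begin{proof}
First let $p<\infty$ and $f\in C_c^\infty$, and put $g(r)=\|f(r,\cdot)\|_{L^p}$. The expansion \eqref{exp} does not require tameness, and $\E e_k=0$. By Lemma \ref{smooth} and \eqref{B}, $\int_I|a_0|\le C\|g\|_{L^q}\ell^\gamma$, and
\[
|d_k(r)|\le Cg(r)h_k^{-\gamma/p}\big(|U_{r_k}-U_{r_{k-1}}|/h_k^\gamma\big)^{1-1/q}.
\]
We have $\E\int_I|U_{r_k}-U_{r_{k-1}}|\dd r\le2h_kv$. Also $(1-\gamma)(1-1/q)-\gamma/p\ge\gamma/q$, by \eqref{B}. H\"older's inequality therefore gives $\E\int_I|d_k|\le C\|g\|_{L^q}h_k^{\gamma/q}v^{1-1/q}$. Summing over $k$ proves the estimate for such $f$.

Smooth majorants of compact null sets now show that the mean occupation measure of $(r,U_r+Z_r)$ is absolutely continuous. Mollification and monotone convergence extend the estimate to Borel $f$. For $p=\infty$, absolute continuity follows from the case of large finite $p$ and $q$, and the estimate is then H\"older's inequality in time.
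\end{proof}

In particular, if $U$ has integrable variation and $f\in L^q([0,1];L^p)$, then
\begin{equation}\label{moll}
\E\int_0^1|P_{1/n}f-f|(r,U_r+Z_r)\dd r\to0.
\end{equation}
For $p=\infty$ this uses absolute continuity and dominated convergence.

\begin{proof}[Proof of the first part of Theorem \ref{T2}]
Let $b^R=b\mathbf 1_{\{|y|\le R\}}$, which lies in $L^q([0,1];L^p)$, and let $X^R$ be the solution given by Theorem \ref{T1}(i). For the smooth drifts $P_{1/n}b^R$, Lemma \ref{krylov} shows that the expected variation $v$ of the drift part satisfies $v\le C_R(1+v^{1-1/q})$. By Fatou's lemma, $X^R-Z$ has integrable variation. By \eqref{moll}, $X^R$ is a classical solution for $b^R$.

Let $X$ be a classical solution for any drift that agrees with $b$ on $\{|y|\le R\}$. Let $\Gamma_t$ be the variation of $X-Z$ on $[0,t]$, and put
\[
\tau_R(X)=\inf\{t:|x|+\Gamma_t+|Z_t|\ge R\}\wedge1,\qquad U=(X-Z)_{\cdot\wedge\tau_R(X)}.
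\]
Before $\tau_R(X)$ we have $|X|<R$, and $U$ has variation at most $R$. Apply Lemma \ref{krylov} to $|b^R|$ on an interval $I$, conditionally on an event known at its left endpoint. The conditional expected variation $v$ of $U$ on $I$ satisfies
\[
v\le C\|b^R\|_{L^q(I;L^p)}(|I|^\gamma+v).
\]
So $v=o(|I|^\gamma)$ uniformly, and $U$ is regular. By \eqref{moll} and Proposition \ref{compare}, $X=X^R$ on $[0,\tau_R(X)]$. This proves uniqueness. It also shows that the $X^{R'}$, $R'\ge R$, coincide up to their common time $\tau_R$.

It remains to exclude explosion. Let $\Gamma^R$ be the variation of $X^R-Z$ on $[0,1]$. By Gronwall's inequality,
\[
\Gamma^R\le C\Big(1+\sup_t|Z_t|+\int_0^1|b_0|(r,X^R_r)\dd r\Big).
\]
Condition on the event $\{\sup|Z-Z^*|\le n\}\in\cF_0$, on which $\sup|Z|$ is integrable. Lemma \ref{krylov} gives $v\le C_n(1+v^{1-1/q})$ for the conditional mean $v$ of $\Gamma^R$, uniformly in $R$. So the $\Gamma^R$ are bounded in probability, and $\PP(\tau_R=1)\to1$. The $X^R$ therefore patch together to a strong classical solution.
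\end{proof}

\section{Necessity of the conditions}\label{sec7}

We condition on $\{L''\equiv0\}$, so that $Z=\sigma B^H-L'$. Fix an integer $\nu\ge|\alpha|+1/\gamma$, and let $\theta=\gamma(1/p-\alpha)$ as before. The two propositions below prove Theorem \ref{T1}(ii) and the second part of Theorem \ref{T2}.

\subsection{The scaling condition}

Supercritical counterexamples of Peano type are known; see \cite{GG}. The construction below also reaches the critical endpoint $q=\infty$. It passes a sign from small scales to large ones and corrects errors on the way, in the spirit of von Neumann's reliable circuits \cite{vN}.

\begin{prop}
If \eqref{B} fails, there are $b\in\sB$ and an approximating sequence whose solutions from $x=0$ do not converge in probability. The drift $b$ is a function, and it admits two strong classical solutions with different laws.
\end{prop}

\begin{proof}
\emph{Step 1: decoupling.} There is $\varrho<1$ such that
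\begin{equation}\label{nelson}
\PP(G\cap G')\le(\PP(G)\PP(G'))^{1/(1+\varrho)}
\end{equation}
whenever $G$ and $G'$ depend on the increments of $Z$ before and after a fixed time, respectively.

Indeed, the Hilbert transform is bounded on $L^2(|\xi|^{1-2H}\dd\xi)$, because $|1-2H|<1$ \cite{HMW}. So multiplication by the indicator of a half-line is bounded for the norm \eqref{spec}. Hence the Gaussian spaces of past and future increments of $B^H$ have maximal correlation $\varrho<1$. Nelson's hypercontractivity theorem \cite{Nel} gives $\E[FF']\le\|F\|_{1+\varrho}\|F'\|_{1+\varrho}$ for functionals $F,F'$ of two such spaces. Apply this conditionally on $L'$. Independence of the increments of $L'$ and Jensen's inequality then give \eqref{nelson}.

\emph{Step 2: construction.} Since \eqref{B} fails, either $\theta\ge1-\gamma$, or $q<\infty$ and $\lambda:=1+q(\theta+\gamma-1)>0$. Choose $r\in(0,1/4)$ with $\eta:=r^\gamma<1/4$, and in the second case also with $2r^\lambda<1$.

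Divide $[0,1]$ into consecutive intervals $T_1,S_1,T_2,S_2,T_3$, where the \emph{slots} $S_i=[t_i,t_i+r)$ have length $r$. On the $T_i$ choose a smooth field $v$ whose noiseless flow acts as follows:
\[
T_1:\ \pm1\mapsto\pm\tfrac\eta2;\qquad T_2:\ (-4\eta,-\eta,\eta)\mapsto(-\tfrac\eta2,\tfrac\eta2,5\eta);\qquad T_3:\ \pm\eta\mapsto\pm\tfrac32.
\]
This is possible because each assignment is increasing: move the points along straight lines. Choose also a smooth field $b^0$ whose noiseless flow over $[0,1]$ sends $-1$ to $3/2$. These requirements concern only $|y|<2$. So we may take $v$ and $b^0$ to be $\nu$th space derivatives of smooth functions supported in $|y|<3$. Define
\[
b^{n+1}(t,y)=\begin{cases}v(t,y),&t\in T_1\cup T_2\cup T_3,\\ -r^{\gamma-1}b^n\big((t-t_i)/r,-y/\eta\big),&t\in S_i.\end{cases}
\]

There are $2^k$ nested slots of generation $k$, each of length $r^k$. Let $k(t)$ be the last generation that contains $t$, with $k(t)=0$ outside $S_1\cup S_2$. Then $b^n(t,\cdot)$ does not depend on $n$ once $n>k(t)$; call the limit $b$. With $k=k(t)\wedge n$, \eqref{bump} gives
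\[
\|b^n(t,\cdot)\|_{L^\infty}\le Cr^{(\gamma-1)k},\qquad\|b^n(t,\cdot)\|_{\alpha,p}\le Cr^{(\theta+\gamma-1)k}.
\]
The set $\{k(t)\ge k\}$ has measure $(2r)^k$. By the choice of $r$, the suprema over $n$ of these two norms lie in $L^1$ and $L^q$, respectively. So $b^n\to b$ in $L^1([0,1];L^\infty)$, and $b^n$ approximates $b$ in $\sB$.

\emph{Step 3: transmission of the sign.} Let $\Psi^n(y;w)$ be the time-one flow with drift $b^n$ and forcing path $w$. It is increasing in $y$. Define
\[
G_n=\{w:\Psi^n(-1;w)\ge1\}\ \ (n\text{ even}),\qquad G_n=\{w:\Psi^n(1;w)\le-1\}\ \ (n\text{ odd}).
\]
Choose $c\in(0,\eta)$ so that forcing of oscillation at most $c$ changes the flows of $v$ and $b^0$ by at most $\eta/2$. Let $w$ be such a forcing. The flow of $b^{n+1}$ across $S_i$ is $y\mapsto-\eta\Psi^n(-y/\eta;w^i)$, where $w^i_u=-(w_{t_i+ru}-w_{t_i})/\eta$.

Let $n$ be even. We claim that $w\in G_{n+1}$ if \emph{both} $w^1$ and $w^2$ lie in $G_n$. Indeed, starting from $1$, the positions after the five intervals are at most $\eta,-\eta,\eta,-\eta,-1$.

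Let $n$ be odd. We claim that $w\in G_{n+1}$ if \emph{at least one} of $w^1,w^2$ lies in $G_n$. Start from $-1$, and recall that in the slots the drift vanishes for $|y|\ge3\eta$. If $w^1\in G_n$, the five positions are at least $-\eta,\eta,4\eta,3\eta,1$. If $w^2\in G_n$, they are at least $-\eta,-4\eta,-\eta,\eta,1$.

Let $p_n$ be the supremum of $\PP(\pm\e h^{-\gamma}Z_{h\cdot}\notin G_n)$ over $h\in(0,1]$ and both signs. Fix $\delta\in(0,1/10)$ with $(5\delta)^{2/(1+\varrho)}\le\delta$. By Lemma \ref{LND}(a), for small $\e$ each of these forcings has oscillation at most $c$ with probability at least $1-\delta$. Stationarity of increments and \eqref{nelson} give
\[
p_0\le\delta,\qquad p_{n+1}\le\delta+2p_n\ \ (n\text{ even}),\qquad p_{n+1}\le\delta+p_n^{2/(1+\varrho)}\ \ (n\text{ odd}).
\]
By induction, $p_n\le2\delta$ for even $n$ and $p_n\le5\delta$ for odd $n$.

Replace $b^n(t,y)$ by $\e^{-1}b^n(t,\e y)$, and likewise $b$. The solutions from $0$ then satisfy $(-1)^nX^n_1\ge1/\e$ with probability at least $1-5\delta>1/2$. They do not converge.

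\emph{Step 4: two solutions.} The drift $b$ is continuous in $y$ for a.e.\ $t$ and lies in $L^1([0,1];L^\infty)$. The solutions with the Lipschitz drifts $\sup_z\{b(t,z)-n|y-z|\}$ decrease, path by path, to the maximal solution, which is therefore strong. The minimal solution is obtained in the same way. If the two coincided almost surely, the Arzel\`a--Ascoli theorem applied to $X^n-Z$ would force $X^n$ to converge. So they differ with positive probability. This remains true without the conditioning on $\{L''\equiv0\}$. Being ordered, they have different laws.
\end{proof}

\subsection{The regularity condition}

Here rapid oscillations of the drift produce a nonzero effective velocity. For a related obstruction with L\'evy noise, see Kremp and Perkowski \cite{KP}.

\begin{prop}
If \eqref{B} holds and \eqref{A} fails, there is a sequence approximating $0$ whose solutions do not converge to $x+Z$.
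\end{prop}

\begin{proof}
Let $h=1/n$ and $\rho=Kh^\gamma$, where the large constant $K$ is fixed below and $n$ is so large that $\rho\le1$. Put $M=1$ if $p\ge2$, and $M=1/\rho$ if $p<2$. Put $\e=(Mh/\rho)^{1/2}$. If $p<2$, the hypotheses give $1/2\le\theta<1-\gamma$, so $\gamma<1/2$. Hence $\e\to0$ in both cases.

Take $f=F^{(\nu)}$ with $0\ne F\in C_c^\infty(0,1)$. Let $\beta(u,\cdot)$ be the $M$-periodization of $f'$ for $u<1/2$, and of $f$ for $u\ge1/2$. Let $\zeta_i$ be independent uniform variables on $[0,M]$, independent of $Z$. Define
\[
b_n(t,y)=\frac{\e\rho}h\,\beta\Big(\frac th-i,\frac y\rho+\zeta_i\Big),\qquad t\in[ih,(i+1)h).
\]
Over this time interval, $X^n-Z$ increases by $\rho\Delta(y_i,w^i)$, where
\[
y_i=X^n_{ih}/\rho+\zeta_i,\qquad w^i_u=(Z_{(i+u)h}-Z_{ih})/\rho,
\]
and $\Delta(y,w)=z_1$ for the solution of $\dot z_u=\e\beta(u,y+z_u+w_u)$, $z_0=0$.

Taylor's formula gives, uniformly in $y$, $w$ and $M$,
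\[
\Delta(y,w)=\e\int_0^1\beta(r,y+w_r)\dd r+\e^2\iint_{0<u<r<1}\partial_y\beta(r,y+w_r)\beta(u,y+w_u)\dd u\dd r+O(\e^3).
\]
All terms vanish unless $y$ is within $1+|w|_{[0,1]}$ of $M\mathbb Z$. The first term has zero integral over a period. Let $\e^2c(w)$ be the integral of the second. Then
\[
\Big|\int_0^M\Delta\dd y-\e^2c(w)\Big|\le C\e^3(1+|w|_{[0,1]}),\qquad\int_0^M\Delta^2\dd y\le C\e^2(1+|w|_{[0,1]}).
\]
Moreover, uniformly in $M\ge1$,
\[
|c(w)|\le C,\qquad|c(w)-c(0)|\le C|w|_{[0,1]},\qquad c(0)=\tfrac14\|f'\|_{L^2}^2>0.
\]
By Lemma \ref{LND}(a), we can fix $K$ so that $\E c(w^i)\ge c(0)/2$ for all $i$ and $n$.

Given $Z$, the $y_i$ are independent and uniform modulo $M$. Since $\rho\e^2/M=h$, the conditional mean of $X^n_1-x-Z_1$ differs from $h\sum_ic(w^i)$ by $O(\e)$ in $L^1$. Its conditional variance has mean $O(\rho)$. The averages $h\sum_ic(w^i)$ are uniformly bounded and have mean at least $c(0)/2$. Hence, for some $c_1>0$ and all large $n$,
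\begin{equation}\label{stokes}
\PP(X^n_1-x-Z_1\ge c_1)\ge c_1.
\end{equation}
By Fubini's theorem, we can fix deterministic values of the $\zeta_i$ for which \eqref{stokes} still holds.

Choose $R$ with $\PP(\sup_t|x+Z_t|>R-1)<c_1/2$. Obtain $\bar b_n$ from $b_n$ by deleting the bumps that do not meet $[-R,R]$. At each time at most $C/(M\rho)$ bumps of width $\rho$ remain. By \eqref{bump} and the failure of \eqref{A},
\[
\|\bar b_n(t,\cdot)\|_{\alpha,p}\le C\,\frac{\e\rho}h\,M^{-1/p}\rho^{-\alpha}\le C\rho^{\frac1{p\wedge2}-\frac1{2\gamma}-\alpha}\le C.
\]
Also $\|P_\delta\bar b_n(t,\cdot)\|_{L^\infty}\le C\delta^{-\nu}\rho^{\nu+1}/h\to0$. So $\bar b_n$ approximates $0$.

Suppose its solutions converged to $x+Z$. For large $n$ they would stay in $[-R,R]$, and so agree with $X^n$, with probability greater than $1-c_1/2$. This contradicts \eqref{stokes}.
\end{proof}

Interlacing $\bar b_n$ with the zero drift shows that \eqref{SDE} is not stable in $\sB$. This completes the proofs of Theorems \ref{T1} and \ref{T2}.

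\end{document}
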